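\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:symp}}
\newtheorem*{thmB}{Theorem \ref{thm:spheres}}
\newtheorem*{thmC}{Theorem \ref{thm:tame}}
\numberwithin{equation}{section}

\title{Symplectomorphisms and exact Lagrangians in Milnor fibers of modality zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the compactly supported symplectomorphism group of every $4$-dimensional $ADE$ Milnor fiber is weakly homotopy equivalent to the corresponding Artin group, and that every closed exact Lagrangian in such a fiber is a vanishing cycle. The main tool is an area estimate for pseudoholomorphic curves that are also Lagrangian.
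\end{abstract}

\maketitle

\section{Introduction}

The Milnor fiber $M_f$ of an isolated hypersurface singularity $f:\C^3\to\C$ comes with Lagrangian spheres, the vanishing cycles, and with symplectomorphisms, the Dehn twists about them. A basic question is whether there is anything else. In positive modality there is: Keating~\cite{Ke} found an exact torus, and by work of Vianna~\cite{Vi} and Capovilla-Searle~\cite[Corollary 1.2]{CS} there are infinitely many. The singularities of modality zero are $A_n,D_n,E_6,E_7,E_8$. Ritter~\cite{Ri} proved that all closed exact Lagrangians in their Milnor fibers are spheres, which leaves open how these spheres can be knotted. We answer the question for all of these singularities. Milnor fibers are completed throughout, and $Br$ denotes the Artin group of the Dynkin diagram.

\begin{theorem}\label{thm:symp}
Let $M_f$ be a $4$-dimensional Milnor fiber of modality zero. The monodromy homomorphism $Br\to\pi_0\Symp_c(M_f)$ is an isomorphism, and the identity component of $\Symp_c(M_f)$ is weakly contractible.
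\end{theorem}

\begin{theorem}\label{thm:spheres}
Every closed connected exact Lagrangian in a $4$-dimensional Milnor fiber of modality zero is Hamiltonian isotopic to a vanishing cycle.
\end{theorem}

Combining Theorem~\ref{thm:spheres} with the tori above gives:

\begin{corollary}
An isolated hypersurface singularity in three variables has modality zero if and only if every closed connected exact Lagrangian in its Milnor fiber is Hamiltonian isotopic to a vanishing cycle.
\end{corollary}

Both theorems are known in type $A$, by work of Seidel~\cite{Se}, Hind~\cite{Hi}, Evans~\cite{Ev} and Wu~\cite{Wu}, so we prove them in types $D$ and $E$. In those types the closest results that we know are categorical. Brav and Thomas~\cite{BT} showed that $Br$ acts faithfully by spherical twists, and Bapat, Deopurkar and Licata~\cite{BDL} classified the spherical objects. For related results on closed rational surfaces see Li, Li and Wu~\cite{LLW}.

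The proofs in type $A$ use almost complex structures tamed by the symplectic form $\omega$. We use instead those for which $\omega$ is \textbf{anti-invariant}, that is, $\omega(J\cdot,J\cdot)=-\omega$; see~\cite{Do,BZ} for earlier appearances of this condition. Every $J$-holomorphic curve is then Lagrangian, so $\omega$ does not control its area. Our main technical result says that some other symplectic form does. The terms in its statement are defined in Section~\ref{sec:background}.

\begin{theorem}\label{thm:tame}
Let $M$ be of type $D$ or $E$. Let $\omega$ be a symplectic form on $M$ that is anti-invariant for a path of almost complex structures $J_t$, $t\in[0,1]$, all standard at infinity. If $J_0$ is tame, then so is $J_1$. If moreover $[\omega]$ is regular, then every class in $H^2(M;\R)$ contains a taming form for $J_1$.
\end{theorem}

The reason is that an infinitesimal deformation of a Lagrangian plane is the differential of a function. In our families this function has no critical points, so it is bounded by its values near infinity, and the area can grow at most exponentially along the family. Theorem~\ref{thm:tame} lets us complete $\omega$ to a definite triple of symplectic forms, in the sense of Donaldson~\cite{Do}, uniquely up to homotopy. The periods of the triple lie in a hyperplane complement, which accounts for the Artin group. The idea of varying the cohomology class to study symplectomorphisms is due to Kronheimer~\cite{Kr2}.

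\subsection{Outline of the article}
Section~\ref{sec:background} reviews ALE spaces and definite triples. Theorem~\ref{thm:tame} is proved in Section~\ref{sec:planes}, Theorem~\ref{thm:symp} in Section~\ref{sec:symp}, and Theorem~\ref{thm:spheres} in Section~\ref{sec:spheres}.

\section{Background}\label{sec:background}

\subsection{Milnor fibers and ALE spaces}\label{sec:ale}
Let $\Gamma\subset SU(2)$ be finite and non-abelian, so that $-1\in\Gamma$ and $\C^2/\Gamma$ is of type $D$ or $E$. Let $M$ be the manifold underlying the minimal resolution, and let $E=E_1\cup\dots\cup E_n$ be the exceptional divisor. We identify the end of $M$ with $\{r\geq1\}\subset\C^2/\Gamma$, where $r$ is the radius, and put $r=1$ elsewhere. The lattice $H_2(M)$ is negative definite. Its classes of square $-2$ are the \textbf{roots}, and the $[E_i]$ are the simple roots. Let $W$ be the Weyl group and $\h=H^2(M;\R)=H^2_c(M;\R)$. A class is \textbf{regular} if it vanishes on no root. The space $\h_\C^{reg}$ of regular complex classes is aspherical, and its fundamental group is the kernel of $Br\to W$~\cite{De}.

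The flat hyperk\"ahler forms $\omega^0_1,\omega^0_2,\omega^0_3$ descend to the end. A $2$-form is \textbf{standard at infinity} if outside a compact set it equals $\sum s_i\omega_i^0$ for some $s\in S^2$. An almost complex structure is standard at infinity if outside a compact set it equals one of the corresponding complex structures. In a compact family the compact set is always taken to be uniform. A \textbf{taming form} for $J$ is a closed $2$-form, positive on complex lines, that equals the flat K\"ahler form of $J$ at infinity. We call $J$ \textbf{tame} if it has a taming form.

Let $\mathcal Z\subset\h^3$ be the set of triples $\zeta$ such that no root is annihilated by all three $\zeta_i$. Kronheimer~\cite{Kr1} constructed a smooth family $X_\zeta$, $\zeta\in\mathcal Z$, of hyperk\"ahler manifolds diffeomorphic to $M$ with the following properties.
\begin{itemize}
\item The K\"ahler forms have classes $\zeta_i$, and differ from $\omega_i^0$ by $O(r^{-4})$, with corresponding decay of derivatives.
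\item For the first complex structure, $X_{(\zeta_1,0,0)}$ is the minimal resolution.
\item For the first complex structure, the $X_{(0,\zeta_2,\zeta_3)}$ form the pullback to $\h^{reg}_\C$ of the versal family of smooth affine surfaces over $\h_\C^{reg}/W$.
\end{itemize}
On the end each K\"ahler form differs from $\omega_i^0$ by the differential of a decaying $1$-form. We cut these $1$-forms off far out, so that from now on the three forms are standard at infinity.

Thus $M_f$ is $X_{(0,\zeta_2,\zeta_3)}$ with its first form. The versal family gives the monodromy $Br\to\pi_0\Symp_c(M_f)$, which lifts the action of $W$ on homology. Since exact K\"ahler forms can be interpolated linearly, its restriction to $\pi_1(\h_\C^{reg})$ is the monodromy of Kronheimer's family. For $\zeta=(0,0,\zeta_3)$ the $E_i$ are Lagrangian. They are the standard vanishing cycles, and the Dehn twists about them are the images of the standard generators of $Br$. Up to Hamiltonian isotopy, the vanishing cycles are the images of the $E_i$ under $Br$.

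\subsection{Definite triples}
A tuple of $2$-forms is \textbf{definite} if the matrix $(\omega_i\wedge\omega_j)$ is positive definite at every point. The following facts are pointwise linear algebra.
\begin{itemize}
\item Almost complex structures inducing the orientation correspond to oriented positive definite planes in $\Lambda^2$, namely their planes of anti-invariant forms. So a definite pair determines $J$ up to sign.
\item A third form is positive on the complex lines of $J$ or of $-J$ if and only if it completes this pair to a definite triple.
\item If $\omega$ is anti-invariant, so is $\eta=\omega(J\cdot,\cdot)=\omega(\cdot,J\cdot)$. Both vanish on complex lines, and together they trivialize the canonical bundle.
\end{itemize}

\begin{lemma}\label{lem:contractible}
The space of $J$ for which a given symplectic form $\omega$ is anti-invariant, with $J$ fixed at infinity, is empty or weakly contractible.
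\end{lemma}
\begin{proof}
At a point, such $J$ correspond to positive rays in $\omega^\perp\cong\R^{2,3}$, and the space of these rays is homotopy equivalent to $S^1$. The lemma follows because $M$ is simply connected and $H^0_c(M)=H^1_c(M)=0$.
\end{proof}

\subsection{Holomorphic curves}\label{sec:curves}
We use positivity of intersections, the adjunction formula and generic transversality as in~\cite{MS}. We also use automatic transversality~\cite{HLS}: an immersed sphere with trivial normal bundle is regular, and its nonzero infinitesimal normal deformations vanish nowhere. None of these facts needs a taming form.

If $J$ is standard on $\{r\geq\rho\}$, then closed curves lie in $\{r\leq\rho\}$ by the maximum principle. All our structures have $c_1=0$. By adjunction and negative definiteness, a simple $J$-sphere is either null-homologous or an embedded representative of a root. Each root has at most one such representative.

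\section{Lagrangian planes and taming forms}\label{sec:planes}

Let $\omega$ be anti-invariant for $J$, and let both be standard on $\{r\geq\rho\}$. Choose linear holomorphic coordinates $(\xi,w)$ on the cover of the end such that $\omega=\re(d\xi\wedge dw)$ and the line $\{\xi=0\}$ is generic. Its stabilizer in $\Gamma$ is then $\pm1$. Let $f_1,f_2,f_3$ be homogeneous generators of the $\Gamma$-invariant polynomials, normalized by $f_j(0,1)=1$. Their degrees $m_j$ are even. By Klein's list of invariants we may assume that $f_1$ has no repeated factor, and we write $m=m_1\geq4$.

A \textbf{plane} is a $J$-holomorphic map $u:\C\to M$ that has intersection number zero with every class in $H_2(M)$, and that lifts for large $|t|$ to
\[
(\xi,w)=(q,t)+O(1/t),\qquad q=q(u)\in\C\setminus\{0\}.
\]
For large $|q|$ the line $\{\xi=q\}$ is an example. Let $\M$ be the space of planes.

Add to $M$ the divisor $\{1/w=0,\ \xi\neq0\}/\pm1$. A plane then extends to a simple sphere meeting this divisor once, transversely. Since $d\xi\wedge dw$ has a double pole there, an immersed plane has trivial normal bundle. So near an immersed plane $\M$ is a surface and $q$ is a local coordinate on it. This divisor is not compact, so we first control the ends of planes.

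\subsection{The end of a plane}
Fix $c$ larger than every $|f_j|$ on $\{r\leq2\rho\}$. Let $A_j\subset\C$ be the complement of $u^{-1}\{|f_j|>c\}$. It is compact and contains $u^{-1}\{r\leq2\rho\}$. The function $f_j\circ u$ is a proper holomorphic map of degree $m_j$ from $\C\setminus A_j$ to $\{|z|>c\}$, with its only pole at infinity. Hence $A_j$ has at most $m_j$ components, and $\frac1{m_j}\log|f_j\circ u/c|$ is the Green function of its complement. Therefore
\begin{equation}\label{eq:potential}
\int\log|t-s|\,d\mu_j(s)=\begin{cases}\log|f_j(u(t))|,&t\notin A_j,\\ \log c,&t\in A_j,\end{cases}
\end{equation}
for a positive measure $\mu_j$ of mass $m_j$ on $A_j$, which gives each component a positive integer mass.

We use two facts from potential theory. A continuum has diameter at most four times its capacity. If a measure of mass $k$ has potential at most $L$ on a compact set, then that set has capacity at most $e^{L/k}$. In particular the components of $A_j$ have diameter at most $4c^{1/m_j}$.

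\begin{lemma}\label{lem:end}
There are constants, independent of $u$ and of $J$ on $\{r<\rho\}$, such that:
\begin{enumerate}
\item if $|q|\geq\epsilon>0$, then $A_j\subset\{|t|\leq C_\epsilon|q|\}$;
\item every component of $A_1$ has diameter at most $C\,\ell(q)$, where $\ell(q)=(1+|q|)^{-1-2/m}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We will rescale a sequence of planes by $t=t_i+\delta_i\tau$ in the domain and by $1/s_i$ in the target, where $|s_i|\to\infty$. Each time, \eqref{eq:potential} shows that the functions $f_j\circ u_i/s_i^{m_j}$ are locally bounded and do not tend to zero. By the two facts above, the components of the $A_j$ shrink to points. A subsequence then converges away from these points to a polynomial map $v:\C\to\C^2/\Gamma$, and $A_j$ converges locally to the zero set of $f_j\circ v$. The invariant form $\xi\,dw-w\,d\xi$ pulls back under $v$ to $\mathcal W\,d\tau$. The function $\mathcal W$ is entire, since the local lifts of $v$ are bounded Puiseux series.

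(1) Let $R_i$ be the maximum of $|t|$ on $\bigcup A_j$, and suppose $R_i/|q_i|\to\infty$. Rescale with $t_i=0$ and $\delta_i=s_i=R_i$. The limit lifts near infinity to $(0,\tau)+O(1/\tau)$, so $\mathcal W=0$. Thus $v$ lies in the image of $\{\xi=0\}$, and $w^2$ is a polynomial. It has the form $\tau^2-e^2$, and $|e|=1$ by the choice of $R_i$.

So $\bigcup A_j$ consists of two clusters near $\pm eR_i$, each carrying half of each $\mu_j$. Let $\delta_i=o(R_i)$ be the larger of their diameters. Choose $t_i$ in that cluster and $t_i'$ in the other. At distance at least $K\delta_i$ from both points, for $K$ large, \eqref{eq:potential} gives
\begin{equation}\label{eq:clusters}
f_j(u_i(t))=(1+O(1/K))\,\big((t-t_i)(t-t_i')\big)^{m_j/2}.
\end{equation}

Suppose that $\delta_iR_i\to\infty$, and rescale with $s_i^2=\delta_i(t_i-t_i')$. By \eqref{eq:clusters} the limit has $w^2\sim\tau$ at infinity, while $\xi/w$ is single-valued there and tends to zero. So $\mathcal W=-w^2(\xi/w)'=O(1/\tau)$, and again $\mathcal W=0$. Now $w^2$ is linear, so all zeros of the $f_j\circ v$ coincide. This contradicts the choice of $\delta_i$.

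Hence $\delta_i\to0$. Fix $K$ large. By \eqref{eq:clusters}, $\xi/w$ is a single-valued holomorphic function, bounded by $1$, outside the two disks of radius $K\delta_i$. It equals $q_i/t+O(t^{-2})$ at infinity, so Cauchy's theorem gives $|q_i|\leq2K\delta_i\to0$. This is a contradiction.

(2) It suffices to consider a sequence with $|q_i|\to\infty$. By (1) we may rescale with $t_i=0$ and $\delta_i=s_i=q_i$. The limit lifts near infinity to $(1,\tau)+O(1/\tau)$, so $\mathcal W=1$. At a point $\tau_0$, choose linear coordinates in which the components of a local lift have different vanishing orders $\kappa<\kappa'$. Then $\kappa+\kappa'=1$, because $\mathcal W(\tau_0)\neq0$. At most one linear factor of $f_1$ has order $\kappa'$. So $f_1\circ v$ vanishes at $\tau_0$ to an order $k\leq(m-2)\kappa+1<m/2$.

The part of $A_1$ converging to $\tau_0$ has mass $k$. By \eqref{eq:potential} it has capacity $O(|q_i|^{-(m-k)/k})$ in the $t$-plane. Since $k\leq m/2-1$, the claim follows.
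\end{proof}

\begin{lemma}\label{lem:count}
Suppose that $J$ is tame. If there are no $J$-spheres, then $q:\M\to\C\setminus\{0\}$ is proper. In any case, the number of immersed planes with a given value of $q$ is bounded by a number $d$ that is constant along paths of tame structures.
\end{lemma}
\begin{proof}
Anti-invariance plays no role here. Let $q$ range over a compact set. By Lemma~\ref{lem:end}(1) and \eqref{eq:potential}, the restrictions of the planes to some fixed set $\{|t|\geq D\}$ form a normal family. The homological condition and the taming form bound the area of the remaining disks. Gromov compactness gives the first claim.

Spheres have index $-2$, so there are none for a generic structure or along a generic path. Here we perturb only in $\{r<\rho\}$. A plane that misses this region lifts to a line in $\C^2$, and so is already regular. Thus the signed number $d$ of planes with given $q$ is a deformation invariant, independent of $q$. For a generic structure these planes are immersed. They all count positively, since every real Cauchy--Riemann operator on their normal bundles is surjective. Immersed planes for the original $J$ persist under perturbation, so there are at most $d$ of them.
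\end{proof}

\subsection{The area estimate}
Choose a $J$-Hermitian metric whose fundamental form $\sigma$ is $dd^c\log(1+r^2)$ on $\{r\geq\rho\}$. It extends over the added divisor, so a plane has finite area $a(u)=\int u^*\sigma$.

\begin{proposition}\label{prop:area}
Along a path of immersed planes with normal velocity $v$,
\[
\int_{u^{-1}\{r\leq\rho\}}|v|\,u^*\sigma\leq C(1+a)\,\ell(q)\,|\dot q|
\qquad\text{and}\qquad
|\dot a|\leq C(1+a)\,\ell(q)\,|\dot q|.
\]
The constant $C$ is locally uniform in $(\omega,J)$.
\end{proposition}
\begin{proof}
The second inequality follows from the first, since $\dot a=\int u^*\iota_vd\sigma$ and $d\sigma$ is supported in $\{r\leq\rho\}$. We may assume $\dot q\neq0$.

Planes are Lagrangian, so $u^*\iota_v\omega$ is closed, and equals $dh$ for a function $h$ on $\C$. Since $v$ vanishes nowhere, \emph{$h$ has no critical points}. On $u^{-1}\{r\leq\rho\}$ the norms $|v|$ and $|dh|$ are comparable. Differentiating $u^*\eta=0$ gives
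\begin{equation}\label{eq:jacobi}
d(dh\circ i)=-u^*\iota_vd\eta.
\end{equation}
The right side is bounded by $C|dh|\,u^*\sigma$, and it vanishes where $r\geq\rho$. So $g=2\,\partial h/\partial t$ vanishes nowhere, is holomorphic outside $A_1$, and has $g(\infty)=\dot q$.

Put $K=4m+2$. By Lemma~\ref{lem:end}(2), $A_1$ is covered by at most $m$ disks $B(t_i,\delta)$ with $\delta\leq C\ell(q)$. We may assume that their centers are more than $3K\delta$ apart: otherwise discard one disk, multiply $\delta$ by $3K+1$, and repeat. Let $H$ be the largest oscillation of $h$ on one of the disks $B(t_i,K\delta)$. We claim that
\begin{equation}\label{eq:osc}
H\leq C\delta|\dot q|.
\end{equation}

The gradient estimate for harmonic functions gives $|g|\leq C_1H/\delta$ on the circles $|t-t_i|=2\delta$. By the maximum principle the same bound holds on their common exterior $U\subset\C\cup\{\infty\}$. Since $g$ has a logarithm on $\C$, the function $\Psi=\log(2C_1H/\delta)-\log g$ is holomorphic on $U$, and its real part is positive.

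As $h$ has no critical points, the oscillation $H$ is attained on a circle $|t-t_i|=K\delta$. So this circle contains a point $t_*$ with $|g(t_*)|\geq H/(\pi K\delta)$, and hence $\re\Psi(t_*)\leq C$. The function
\[
F=\frac{\Psi-\Psi(\infty)}{\Psi+\overline{\Psi(\infty)}}
\]
satisfies $|F|<1$ and $F(\infty)=0$. Cauchy's formula on $U$ gives $|F(t_*)|\leq2m/(K-2)=1/2$. Therefore $\re\Psi(\infty)\leq3\re\Psi(t_*)\leq C$, which is \eqref{eq:osc}.

On each disk $B=B(t_i,2\delta)$, subtract a constant from $h$ so that $|h|\leq H$. Multiply \eqref{eq:jacobi} by $h$ and integrate by parts. This gives
\[
\|dh\|^2_{L^2(B)}\leq CH^2+CH\sqrt a\,\|dh\|_{L^2(B)},
\]
so $\|dh\|_{L^2(B)}\leq CH(1+\sqrt a)$. The Cauchy--Schwarz inequality and \eqref{eq:osc} finish the proof.
\end{proof}

\begin{proposition}\label{prop:sweep}
Suppose that $J$ is tame and that there are no $J$-spheres. Then the planes of area at most $a_0$ cover a dense subset of $M$. The number $a_0$ depends only on $d$ and on the constant in Proposition~\ref{prop:area}.
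\end{proposition}
\begin{proof}
Let $Y\subset\C$ consist of $0$ and the values of $q$ on non-immersed planes. It is closed by Lemma~\ref{lem:count}. We first show that it has zero one-dimensional Hausdorff measure. At a non-immersed plane the generalized normal bundle has negative degree. So every infinitesimal deformation is tangent to the curve and has $\dot q=0$. Locally $\M$ is the zero set of a smooth map $k:\R^N\to\R^{N'}$, and $q$ extends smoothly to $\R^N$. By Lagrange multipliers, the corresponding points of $Y$ are values of
\[
(x,\lambda,\lambda')\longmapsto q(x)-\lambda\cdot k(x)-i\,\lambda'\cdot k(x)
\]
at points where its differential vanishes. For a smooth map such values have Hausdorff dimension zero~\cite[3.4.3]{Fe}.

Over $\C\setminus Y$ the map $q$ is a covering of degree at most $d$. Let $\M_0$ be a component of this covering that contains a line lying in the end. The length metric $\ell(q)|dq|$ on $\C\setminus Y$ has a finite diameter $D$, which does not depend on $Y$. A connected covering of degree at most $d$ has diameter at most $2(d+1)D$. By Proposition~\ref{prop:area}, $\log(1+a)$ is Lipschitz for this metric. So $a\leq a_0$ on $\M_0$.

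The evaluation map $ev:\M_0\times\C\to M$ is a local diffeomorphism. Suppose that it misses an open set. Choose nonnegative compactly supported $4$-forms $\nu_0,\nu_1$ of integral $1$, supported in that open set and in the image of $ev$ respectively. Then $\nu_1-\nu_0=d\psi$ with $\psi$ compactly supported. Let $\M'\subset\M_0$ be the part lying over a large disk from which finitely many small disks covering $Y$ have been removed. The map $ev$ is proper on $\M'\times\C$. Apply Stokes' theorem and Proposition~\ref{prop:area}, with $\rho$ enlarged to include the support of $\psi$. We obtain
\[
\Big|\int_{\M'\times\C}ev^*\nu_1\Big|\leq C(1+a_0)\int_{\partial\M'}\ell(q)\,|dq|.
\]
The right side can be made arbitrarily small, while the left side stays bounded away from zero. This is a contradiction.
\end{proof}

\subsection{Constructing taming forms}
The next lemma is a local version of Gromov's construction of taming forms by integrating over families of curves~\cite{Gr}.

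\begin{lemma}\label{lem:crofton}
Let $Q\subset M$ be compact, and let $\Sigma$ be a compact connected Riemann surface with nonempty boundary. Let $u:\Sigma\to M$ be $J$-holomorphic, with $u(\partial\Sigma)\cap Q=\emptyset$. Then near $Q$ there is a closed form, Poincar\'e dual to $u$, that is nonnegative on all complex lines and positive on those at points of $Q\cap u(\Sigma)$.
\end{lemma}
\begin{proof}
Impose no boundary condition. By unique continuation the linearized operator is then surjective, even with a $1$-jet prescribed at an interior point. So $u$ lies in a finite-dimensional family of $J$-holomorphic maps for which evaluation of holomorphic $1$-jets is a submersion at each point of $u^{-1}(Q)$. Average the currents of integration against a smooth bump probability measure centered at $u$. The result is smooth and closed near $Q$, and nonnegative by positivity of intersections. Given a complex line at a point of $Q\cap u(\Sigma)$, there are members of the family arbitrarily near $u$ that cross it transversely. So the form is positive on that line.
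\end{proof}

\begin{thmC}
Let $\omega$ be anti-invariant for a path $J_t$, all standard at infinity. If $J_0$ is tame, then so is $J_1$. If moreover $[\omega]$ is regular, then every class contains a taming form for $J_1$.
\end{thmC}
\begin{proof}
Tameness is an open condition. So suppose that $J_t$ is tame for $t<t_0$. We prove both conclusions for $J=J_{t_0}$.

Take $t_i\nearrow t_0$. Perturb $\omega$ slightly, with compact support, into a regular class, and perturb $J_{t_i}$ so that it remains anti-invariant and tame. For the perturbed structure there are no spheres: a sphere would be Lagrangian, hence not a root, hence null-homologous, contradicting tameness. The perturbed structures converge to $J$ and have the same number $d$. So Proposition~\ref{prop:sweep} applies to all of them with one constant $a_0$.

Fix $Q=\{r\leq R\}$ with $R>2\rho$, and let $x\in Q$. Take planes of area at most $a_0$ through points converging to $x$. Fish's theorem~\cite{Fi} says that curves of bounded area and genus subconverge to a nodal curve after trimming outside a given compact region. It does not require a taming form. We obtain a nodal $J$-curve $C_x$ of genus zero through $x$, with boundary outside $Q$. Each of its connected components has boundary, and $C_x$ has intersection number zero with $H_2(M)$.

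It follows that no nonzero positive real combination of $J$-spheres is null-homologous. Indeed, take $x$ in the support of such a combination. Some irreducible component of $C_x$ meets the support without lying in it, and so has positive intersection number with the combination. By Section~\ref{sec:curves}, the simple $J$-spheres are therefore embedded and finite in number. There are none if $[\omega]$ is regular.

Let $T$ be a closed positive current of bidimension $(1,1)$ supported in $Q$. First suppose that $T$ is null-homologous. If $x$ lies on no sphere, then it lies on an irreducible component of $C_x$ with boundary. The form that Lemma~\ref{lem:crofton} attaches to this component pairs to zero with $T$, so $x\notin\operatorname{supp}T$. By the constancy theorem $T$ is a nonnegative combination of spheres, and so $T=0$. Next suppose that $[\omega]$ is regular, and let $T$ have any homology class. Then Lemma~\ref{lem:crofton} applies to all components of $C_x$. The sum of the resulting forms is exact, so again $T=0$.

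We now use Sullivan's duality argument~\cite{Su}. The positive currents of mass one on $Q$ form a compact convex set, which we have shown to be disjoint from the annihilator of the closed forms. By the Hahn--Banach theorem some closed form $\beta$ is positive on complex lines over $Q$. If $[\omega]$ is regular, the same argument gives an exact such form. Adding a large multiple of it to a closed form, we may then take $\beta$ in any class.

Finally, $\beta$ is exact on the end. Cut off a primitive in $\{2\rho\leq r\leq R\}$, and add $dd^c\chi(\log r)$. Here $\chi$ vanishes for $r\leq\rho$ and is strictly convex for $r>\rho$. We choose $\chi'$ and $\chi''$ large on the cutoff region, and $\chi$ equal to the flat potential plus a constant for large $r$. The result is a taming form in the class of $\beta$.
\end{proof}

\section{Symplectomorphism groups of Milnor fibers}\label{sec:symp}

Let $G$ be the group of compactly supported diffeomorphisms of $M$ that act trivially on homology. Write $\Symp^h(\omega)\subset G$ for the stabilizer of $\omega$. Let $P\to\mathcal Z$ be the principal $G$-bundle whose fiber over $\zeta$ consists of the diffeomorphisms $M\to X_\zeta$ that respect the ends and the marking of homology. Pulling back the three forms maps $P$ equivariantly to the space of closed definite triples that equal $(\omega^0_1,\omega_2^0,\omega_3^0)$ at infinity. Let $\T$ be the union of the components of this space that meet the image. Let $\mathcal S^i$ be the space of forms that occur as the $i$th member of a triple in $\T$.

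\subsection{Completing a symplectic form to a triple}
We call a map a \textbf{trivial fibration} if, for every family in its target parametrized by a disk, every lift over the boundary extends to a lift over the disk. Such a map is a weak equivalence, and so are all its pullbacks.

\begin{lemma}\label{lem:forget}
The map $\T\to\mathcal S^1$ is a trivial fibration. So is the map
\[
(\omega_1,\omega_2,\omega_3)\longmapsto(\omega_1,[\omega_2],[\omega_3])\in\mathcal S^1\times\h\times\h
\]
over the locus where $[\omega_1]$ is regular. The same holds after any constant rotation of the triples.
\end{lemma}
\begin{proof}
Take a disk of forms $\omega_1$, completed to triples over the boundary. Each $\omega_1$ belongs to some triple, so it is anti-invariant for some tame structure, with either of the two behaviors at infinity used below. By Lemma~\ref{lem:contractible} and Theorem~\ref{thm:tame}, all such anti-invariant structures are tame.

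Over the boundary, the pair $(\omega_3,\omega_1)$ defines a structure tamed by $\omega_2$. Extend it over the disk, keeping $\omega_1$ anti-invariant, by Lemma~\ref{lem:contractible}. Taming is an open convex condition, so a partition of unity extends $\omega_2$ as a family of taming forms. Now $(\omega_1,\omega_2)$ is a definite pair over the whole disk. The structure it defines is tamed by $\omega_3$ over the boundary, and we extend $\omega_3$ in the same way. If $[\omega_1]$ is regular, Theorem~\ref{thm:tame} lets us prescribe the classes of both extensions.
\end{proof}

For a triple and $s\in S^2$, let $J^s$ be the structure tamed by $\sum s_i\omega_i$ for which the combinations orthogonal to $s$ are anti-invariant. The next lemma is the usual twistor family count, as in~\cite{BL,Kr2}.

\begin{lemma}\label{lem:roots}
For every triple in $\T$ and every root $\alpha$, there is an $s$ such that $\alpha$ is represented by a genus zero stable $J^s$-curve. In particular, the periods of the triple lie in $\mathcal Z$.
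\end{lemma}
\begin{proof}
Count modulo $2$ the spheres of class $\alpha$ in a generic tame perturbation of the family $\{J^s\}$. The class $\alpha$ is primitive, and two distinct simple spheres occur for the same structure only in codimension $4$. So the count is invariant under deformations of the triple. For $X_\zeta$ with $\zeta$ generic, the periods force $s$ to be the direction of $\zeta(\alpha)\in\R^3$. For that $s$ there is exactly one curve, a smooth $(-2)$-sphere. It is regular in the family, because the period of the holomorphic $2$-form on $\alpha$ vanishes transversely. So the count is $1$, and Gromov compactness finishes the proof.
\end{proof}

\subsection{Regular classes}
Let $\mathcal K=\Symp_c((\C^2\setminus0)/\Gamma)$. Scalars give an effective Hamiltonian action of the circle $U(1)/\pm1$ on this cone. Let $\tau\in\mathcal K$ be the associated fibered twist, which rotates the levels of $r$ by an angle that increases from zero to one full turn.

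\begin{lemma}\label{lem:cone}
The components of $\mathcal K$ are weakly contractible, and $\pi_0\mathcal K$ is the infinite cyclic group generated by $\tau$.
\end{lemma}
\begin{proof}
The action on the flat trivialization of the canonical bundle gives a homomorphism from $\pi_0\mathcal K$ to $H^1_c((\C^2\setminus0)/\Gamma)\cong\Z$. It is nonzero on $\tau$, so $\tau$ has infinite order.

Let $N$ be the symplectic cut of $\C^2/\pm1$ along a small level of $r$. It is the total space of $\mathcal O(-2)$, with zero section $S_0$. In the rest of the proof everything is invariant under $\Gamma/\pm1$. By dilation, $\mathcal K$ is weakly equivalent to $\Symp_c(N\setminus S_0)$. Up to homotopy there is a fibration
\[
\mathcal K\longrightarrow\Stab(S_0)\longrightarrow\mathcal G_0,
\]
where $\Stab(S_0)\subset\Symp_c(N)$ and $\mathcal G_0$ is the group of automorphisms of the symplectic normal bundle that cover symplectomorphisms of $S_0$. The quotient of $S_0$ has three cone points, so the identity component of $\mathcal G_0$ retracts onto the circle of fiber rotations. The boundary map sends this circle to $\tau^{\pm1}$. It therefore suffices to show that every based family $\phi_s\in\mathcal K$, $s\in S^k$, is null-homotopic in $\Stab(S_0)$.

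Cut $N$ beyond the supports to obtain a ruled surface $\pi:\mathbb F_2\to S^2$, with form $\omega$ and a second section $S_\infty$. Join the standard complex structure to its pullbacks by $\phi_s$ through tame structures $J_{s,t}$ that are standard near both sections.

The fiber class $F$ does not degenerate. Indeed, an irreducible curve other than $S_0$ meets $S_0$ nonnegatively and has positive area, which forces it to meet $S_\infty$ positively. So a degenerate fiber would consist of $jS_0$ and one curve of class $F-jS_0$, and adjunction gives $j=0$. Thus each $J_{s,t}$ defines a ruling~\cite{Gr}.

Map each fiber biholomorphically to the standard fiber through the same point of $S_\infty$, preserving $S_0$ and inducing the identity on the normal bundle of $S_\infty$. This defines diffeomorphisms $\psi_{s,t}$ with $\psi_{s,0}=\mathrm{id}$ and $\psi_{s,1}=\phi_s$. The forms $(\psi_{s,t})_*\omega$ make up a family over $S^{k+1}$, and each is positive on the fibers of $\pi$ and on both sections. Add $\kappa\,\pi^*(\text{area})$ and let $\kappa$ increase from $0$. The forms remain symplectic, and for large $\kappa$ so do their linear interpolations with $\omega+\kappa\,\pi^*(\text{area})$. So the family extends over a ball, with both sections symplectic.

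For each of these forms, use the symplectic neighborhood theorem to replace $S_\infty$ by the infinite flat end, and rescale to restore the area of $S_0$. The choices involved are contractible, because $S_\infty$ and its normal bundle are fixed. By Moser's theorem we obtain a bundle over the ball with fiber $N$ and structure group $\Stab(S_0)$. Its restriction to $S^{k+1}$ has clutching function $\phi_s$, which is therefore null-homotopic.
\end{proof}

\begin{proposition}\label{prop:regular}
If $\zeta_1$ is regular and $\omega$ is the first form of $X_\zeta$, then $\Symp^h(\omega)$ is weakly contractible.
\end{proposition}
\begin{proof}
By Moser's theorem we may take $\omega$ to be a circle-invariant K\"ahler form on the minimal resolution, flat at infinity. The spheres $E_i$ then meet orthogonally.

\textbf{Reduction to the stabilizer of $E$.} By Lemma~\ref{lem:forget}, the triples $(\omega,\omega_2,\omega_3)$ with $\omega_2,\omega_3$ exact form a weakly contractible space, on which $\Symp^h(\omega)$ acts. For such a triple, Lemma~\ref{lem:roots} represents each simple root by a curve for the structure $J^{(1,0,0)}$. The components of this curve are positive roots, so it is a single embedded sphere. We get a continuous equivariant map to the space of positively transverse configurations of symplectic spheres in the classes $[E_i]$. Hence the orbit map of $E$ into that space is null-homotopic.

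The subspace of orthogonal configurations is weakly equivalent to the whole space, by Gompf's isotopy (see~\cite{Ev}). The orbit map is a fibration over a union of components of that subspace, with fiber $\Stab(E)$. So $\pi_k\Stab(E)\to\pi_k\Symp^h(\omega)$ is onto for all $k\geq0$.

\textbf{The stabilizer.} As in~\cite{Ev}, there is a fibration up to homotopy
\[
\Symp_c(M\setminus E)\longrightarrow\Stab(E)\longrightarrow\mathcal G,
\]
where $\mathcal G$ is the group of germs along $E$. The group $\mathcal G$ is an extension of the symplectomorphisms of the spheres fixing the nodes by the normal gauge transformations that are trivial at the nodes. The first group is homotopy equivalent to a torus, with one rotation for each sphere other than the trivalent one. The second is homotopy equivalent to a lattice, with a factor $\Z^k/\Z$ for each sphere with $k$ nodes.

The boundary map sends the rotation of a sphere to the gauge generators of its neighbors at the common nodes. Working inward from the leaves of the diagram, we see that this map $\Z^{n-1}\to\Z^{n-2}$ is onto. So $\mathcal G\simeq S^1$. The circle action generates $\pi_1\mathcal G$, since it rotates the neighbors of the trivalent sphere once.

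On $M\setminus E$ we have $\omega=dd^c\varphi$, where $\varphi$ is circle-invariant, flat at infinity, and tends to $-\infty$ along $E$. It is convex in $\log r$ along each $\C^*$-orbit, so it has no critical points. Conjugating by its Liouville flow pushes any compact family in $\Symp_c(M\setminus E)$ into the flat end. Thus $\Symp_c(M\setminus E)\simeq\mathcal K$. The boundary map sends the generator of $\pi_1\mathcal G$ to $\tau^{\pm1}$. By Lemma~\ref{lem:cone}, $\Stab(E)$ is weakly contractible.
\end{proof}

\subsection{The exact class}

\begin{thmA}
The monodromy $Br\to\pi_0\Symp_c(M_f)$ is an isomorphism, and the identity component of $\Symp_c(M_f)$ is weakly contractible.
\end{thmA}
\begin{proof}
By Lemma~\ref{lem:roots}, periods define a map $\T\to\mathcal Z$. Write $\T_V$ and $P_V$ for the preimages of $V\subset\mathcal Z$. Call $V$ \emph{small} if it is convex and, after a constant rotation of the triples, $\zeta_1$ is regular on $V$. Every point of $\mathcal Z$ has small neighborhoods.

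Let $V$ be small, fix a regular class $b$, and let $\mathcal S^2_b\subset\mathcal S^2$ consist of the forms of class $b$. Let $\T'_V$ be the space of pairs consisting of $\zeta\in V$ and a triple with periods $(\zeta_1,b,0)$. Lemma~\ref{lem:forget} gives trivial fibrations over $V$,
\[
\T_V\longrightarrow\{(\omega_1,\zeta)\in\mathcal S^1\times V:[\omega_1]=\zeta_1\}\longleftarrow\T_V'\longrightarrow\mathcal S^2_b\times V.
\]
So each inclusion $\T_\zeta\subset\T_V$ is a weak equivalence. Since $\mathcal Z$ is connected and every component of $\T$ meets the image of $P$, it follows that $P_\zeta\to\T_\zeta$ is surjective on components for all $\zeta$.

Now $\T_\zeta$ is weakly equivalent to the space of forms in $\mathcal S^1$ of class $\zeta_1$. By Moser's theorem and the surjectivity just proved, this space is a single $G$-orbit. Its stabilizer is weakly contractible by Proposition~\ref{prop:regular}. Hence $P_\zeta\to\T_\zeta$ is a weak equivalence, and so is $P_V\to\T_V$ for every small $V$.

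A map that is a weak equivalence over each member of an open cover closed under finite intersections is a weak equivalence~\cite{Mc}. Apply this over $B=\{\zeta_1=0\}=\h_\C^{reg}$, and then use Lemma~\ref{lem:forget} once more. We get $G$-equivariant weak equivalences
\[
P_B\longrightarrow\T_B\longrightarrow\{\omega_1\in\mathcal S^1:[\omega_1]=0\}=G/\Symp^h(M_f).
\]
The last equality is Moser's theorem, since $B$ is connected. Comparing the homotopy fibers of the orbit maps from $G$ gives a weak equivalence $\Omega\h_\C^{reg}\simeq\Symp^h(M_f)$. On components it is the monodromy of Kronheimer's family. As $\h_\C^{reg}$ is aspherical, the identity component is weakly contractible, and $\ker(Br\to W)$ maps isomorphically onto $\pi_0\Symp^h(M_f)$.

A compactly supported diffeomorphism acts on $H_2(M)$ by an isometry that is trivial on the discriminant group $H_1(S^3/\Gamma)$. Diagram automorphisms act faithfully on this group, so the isometry lies in $W$. The five lemma finishes the proof.
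\end{proof}

\section{Exact Lagrangians in Milnor fibers of modality zero}\label{sec:spheres}

We follow a Lagrangian sphere through a family of almost complex structures and record how it breaks, in the spirit of Thomas and Yau~\cite{TY}.

Let $(\omega,\eta_2,\eta_3)$ be a definite triple that equals $(\omega^0_1,\omega^0_2,\omega^0_3)$ at infinity, in which only $\omega$ need be closed. For $c\in\R/2\pi\Z$, let $J(c)$ be the structure defined by the pair $(\omega,\ \cos c\,\eta_2+\sin c\,\eta_3)$. We call an embedded sphere \textbf{special}, of phase $c$, if it is $J(c)$-holomorphic. Special spheres are Lagrangian. We use only triples that are deformations, with $\omega$ fixed, of closed triples. So every $J(c)$ is tame by Theorem~\ref{thm:tame}. There are finitely many roots, so special spheres satisfy Gromov compactness in compact families of triples.

\begin{lemma}\label{lem:persist}
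A special sphere persists, uniquely and through a Hamiltonian isotopy, under small deformations of $(\eta_2,\eta_3)$.
\end{lemma}
\begin{proof}
Nearby Lagrangian spheres are graphs of forms $dh$. As in \eqref{eq:jacobi}, the linearized equation for the sphere and its phase is $Lh+\dot c\,p=0$. Here $L$ is a second order elliptic operator with no zeroth order term, and $p$ is a nowhere vanishing function. Evaluating at a maximum and at a minimum of $h$ gives $\dot c=0$, and then $h$ is constant by the strong maximum principle. Modulo constants, the operator in $(h,\dot c)$ is therefore injective of index zero. The implicit function theorem applies.
\end{proof}

Let $\mathcal V$ be the set of spheres that are Hamiltonian isotopic to vanishing cycles.

\begin{lemma}\label{lem:break}
Suppose that special spheres $S_i$ converge to a curve whose image consists of at most two special spheres, all in $\mathcal V$. Then $S_i\in\mathcal V$ for large $i$.
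\end{lemma}
\begin{proof}
Roots are primitive, so the case of one sphere follows from Lemma~\ref{lem:persist}. Suppose that there are two. Their intersection number is positive. It is $1$, because otherwise their sum would be null-homologous. So they have a neighborhood that is an $A_2$ Milnor fiber, and it contains $S_i$ for large $i$. By~\cite{Hi,Wu}, $S_i$ is Hamiltonian isotopic to the image of one of the two spheres under a product of Dehn twists about them. Dehn twists about members of $\mathcal V$ preserve $\mathcal V$.
\end{proof}

\begin{lemma}\label{lem:start}
Fix $\zeta_3$ positive on the simple roots. For every $b\in\h$, all special spheres of $X_{(0,b,\zeta_3)}$ lie in $\mathcal V$.
\end{lemma}
\begin{proof}
Use Moser's theorem to make the first form independent of $b$. Orient special spheres so that their classes are positive roots. The phase of a sphere of class $\alpha$ is determined by its slope $b(\alpha)/\zeta_3(\alpha)$. The components of a limit curve are positive roots of equal slope.

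A simple root cannot split. So by Lemma~\ref{lem:persist} and compactness, the class $[E_i]$ has a special representative for every $b$, and it is Hamiltonian isotopic to the representative $E_i$ at $b=0$.

Now let $S$ be special in a non-simple class $\alpha$, and argue by induction on the height of $\alpha$. Choose $i$ with $\alpha\cdot E_i=-1$. Move $b$ along a generic path to a point where $\alpha$ and $[E_i]$ have the same slope. The sphere $S$ cannot persist to that point, by positivity of intersections. So it breaks somewhere along the path. By genericity, the classes of the components span a space of rank two. Positive roots with pairwise nonnegative intersection numbers are linearly independent, so there are exactly two components. Both have smaller height than $\alpha$, and Lemma~\ref{lem:break} gives $S\in\mathcal V$.
\end{proof}

\begin{thmB}
Every closed connected exact Lagrangian $S\subset M_f$ is Hamiltonian isotopic to a vanishing cycle.
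\end{thmB}
\begin{proof}
By~\cite{Ri}, $S$ is a sphere. Start with the triple of $X_{(0,b,\zeta_3)}$ for a generic $b$. The forms $\eta_2,\eta_3$ have no common zero on $S$, since the triple is definite and $\omega|_S=0$. So $(\eta_2+i\eta_3)|_S$ has a phase $S\to S^1$, which lifts to $\R$. Extend the lift to a compactly supported function $\Theta$ on $M$. Replacing $\eta_2+i\eta_3$ by $e^{-it\Theta}(\eta_2+i\eta_3)$ gives a path of triples, and $S$ is special at $t=1$.

Rotating $(\eta_2,\eta_3)$ by a small nonnegative bump function changes the phase of a special sphere that meets its support to first order. This follows from the maximum principle as in Lemma~\ref{lem:persist}. So the phases of distinct spheres can be varied independently. By the Sard--Smale theorem we may perturb the path, fixing $t=0$, so that no three special spheres ever have the same phase. By Lemma~\ref{lem:persist}, this changes $S$ only by a Hamiltonian isotopy.

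Let $I\subset[0,1]$ be the set of times at which some special sphere is not in $\mathcal V$. It is open by Lemma~\ref{lem:persist}. It is closed by Gromov compactness and Lemma~\ref{lem:break}. It does not contain $0$, by Lemma~\ref{lem:start}. So $I$ is empty, and $S\in\mathcal V$.
\end{proof}

\end{document}
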